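# Random walks on conservative particle systems: limit theorems at every density and zero speed at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a uniformly elliptic, finite-range random walk driven by a particle system in equilibrium. For a Poisson cloud of independent particles we prove a strong law of large numbers in every dimension and at every density. We also prove a functional central limit theorem for $d\ge3$, and for $d=2$ unless the walk has the same velocity as the particles. For the one-dimensional symmetric exclusion process we prove that the speed exists at the critical density, vanishes there, and is continuous there. In dimensions $d\ge2$ the method extends the approximate regeneration of Comets and Zeitouni to environments that are not uniformly mixing.

## 1. Introduction

### The model

We consider two stationary environments $(\eta_n)_{n\ge0}$, with density $\rho$ and equilibrium law $\pi$.

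**(PC) The Poisson cloud on $\mathbb Z^d$.** Each site initially holds an independent Poisson($\rho$) number of particles, with $\rho>0$. The particles perform independent random walks with step law $p$. We assume that $p$ has an exponential moment and is not supported in an affine hyperplane. This includes simple, lazy and biased walks, and continuous-time walks observed at integer times.

**(EX) The symmetric simple exclusion process on $\mathbb Z$,** with $0<\rho<1$. We use the stirring construction. Each site carries a label with an independent Bernoulli($\rho$) colour, and the labels at the ends of each edge are exchanged at a fixed rate. Here $p$ denotes the law of a label's displacement in unit time.

Given the environment, the walk starts at $X_0=0$ and jumps by $z$ at time $n$ with probability $\alpha(\hat\eta_n,z)$, where $\hat\eta_n=\eta_n(X_n+\cdot)$. The law $\alpha(\eta,\cdot)$ is supported in a fixed finite set $\mathcal J\subset\mathbb Z^d$. It depends only on the restriction of $\eta$ to a fixed finite set $\Lambda$. We assume uniform ellipticity:
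$$\alpha(\eta,\cdot)\ge\kappa\,a(\cdot)\quad\text{for all }\eta .$$
Here $0<\kappa<1$, and $a$ is a probability on $\mathcal J$ not supported in an affine hyperplane. If $d=1$, we assume that $a$ charges every point of $\mathcal J$.

### Previous results

For (PC), a law of large numbers (LLN) and a central limit theorem (CLT) are known at high density under a drift assumption [3, 9]. The best non-perturbative results for $d\ge2$ are due to Bethuelsen and Völlering [2]. For a walk that sees whether its own site is occupied, they prove the LLN for $d\ge5$ and the diffusive functional CLT for $d\ge9$. They suggest that $d\ge3$ may be within reach, and that $d\le2$ requires new methods.

In $d=1$ the standard *nearest-neighbour model* steps right with probability $p_\bullet$ on occupied sites and $p_\circ$ on empty ones, where $0<p_\circ<p_\bullet<1$. Hilário, Kious and Teixeira [10] proved the LLN except at two possible densities. Conchon-Kerjan, Kious and Rodriguez [5] showed that these two coincide. Thus, for (EX), there is a density $\rho_c$ such that the speed exists and is negative on $(0,\rho_c)$, and exists and is positive on $(\rho_c,1)$.

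The existence, value and continuity of the speed at $\rho_c$ form the first open question of [5]. For biased Poisson clouds, Conchon-Kerjan and Palaniappan [6] prove the LLN except at one density and leave that case open.

### New results

**Theorem 1.** For (PC) in every dimension $d\ge1$, and for (EX), at every density there is a deterministic $v=v(\rho)$ such that $X_n/n\to v$ almost surely.

**Theorem 2.** Consider (PC) at any density. Suppose that $d\ge3$, or that $d=2$ and $v$ differs from the mean of $p$. Then, under the annealed law, $N^{-1/2}(X_{\lfloor Nt\rfloor}-Ntv)_{0\le t\le1}$ converges to a Brownian motion with positive definite covariance.

**Theorem 3.** For the nearest-neighbour model on (EX), if $0<\rho_c<1$, then $v(\rho_c)=0$ and $v$ is continuous at $\rho_c$.

We do not treat exclusion in $d\ge2$. Also, for $d\ge5$ the paper [2] needs no ellipticity and gives exponential deviation bounds, which we do not recover.

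### Method

The key idea comes from Comets and Zeitouni [4]. By ellipticity, each step can be declared *blind* with probability $\kappa$, independently of the environment, and a blind step has law $a$. A long blind run separates what the walk has seen from what it will see. Splitting off a common part of the possible laws of the future then gives an approximate regeneration time.

Their uniform mixing hypothesis is not available for conservative systems. We replace it by two facts, proved in Section 4.

- After a blind run, the walk depends only on a sparse random thinning of the cloud.
- Conditioning the cloud on an event of polynomially small probability has little effect on that thinning.

Section 2 supplies a candidate velocity, and Sections 5 and 6 prove the limit theorems for $d\ge2$. The one-dimensional results (Sections 3 and 7) combine Section 2 with planarity.

### Conventions

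We work in the frame moving with the mean of $p$, so that this mean is zero. The sites at time $n$ then form a translate of $\mathbb Z^d$, which affects nothing below. Let $R\ge1$ bound the norms of the jumps and of the points of $\Lambda$. A particle or label $Y$, with transition kernel $p_n$, satisfies
$$p_n(x,y)\le Cn^{-d/2},\qquad P(|Y_n-Y_0|\ge r)\le Ce^{-c\min(r,\,r^2/n)}. \tag{1}$$

Write $P_Q$ for the annealed law when $\eta_0$ has law $Q$, write $P_\eta$ when $\eta_0=\eta$, and put $P=P_\pi$. Since $\pi$ is invariant in space and time,
$$Q\le M\pi\quad\Longrightarrow\quad P_Q(X_k=x,\ \hat\eta_k\in\cdot\,)\le M\pi\quad\text{for all }k,x. \tag{2}$$
In particular, $P(\hat\eta_k\in\cdot)\le(2Rk+1)^d\pi$.

A sequence of events holds *with overwhelming probability* (w.o.p.) if the complements have probability $O(n^{-K})$ for every $K$. The norm $\|\cdot\|$ on measures is total variation. Probabilities of events in a bounded space-time region are continuous in $\rho$.

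## 2. A candidate velocity

The next result is in the spirit of Zerner's non-ballistic law of large numbers [16].

**Proposition 4.** Consider (PC) or (EX). Let $e$ be a unit vector, let $w>0$, and let $\rho_i\to\rho$ be densities. Suppose that at each $\rho_i$ we have $\limsup X_n\cdot e/n\ge2w$ with positive probability. Then there is $u$ in $\mathcal U=\{u:u\cdot e\ge w,\ |u|\le R\}$ such that, at density $\rho$,
$$P\big(\limsup|X_n/n-u|\le\varepsilon\big)>0\quad\text{for every }\varepsilon>0. \tag{3}$$

*Proof.* Call $n$ a *record* if $(X_n-X_k)\cdot e\ge w(n-k)$ for all $k\le n$. Fix $u\in\mathcal U$, $0<\varepsilon\le w/2$ and $b\in\mathbb N$. Put
$$C_t(n)=\{|X_{n+s}-X_n-su|\le\varepsilon s+b\ \text{ for }0\le s\le t\},$$
$$\Psi_\rho(m,t)=\sum_{|x|\le Rm}P\big(|x+X_{s-m}-su|\le\varepsilon s+b\ \text{ for }m\le s\le t\big).$$
We first show that for $t>m\ge4(b+2R)/w$, almost surely,
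$$\limsup_{N\to\infty}\frac1N\#\{n\le N:\ n\text{ is a record and }C_t(n)\text{ holds}\}\le Ce^{-cm}+\Psi_\rho(m,t), \tag{4}$$
with constants locally uniform in $\rho$.

In this proof, "particle" means "label" for (EX). A particle is *seen* at time $k$ if it lies in $X_k+\Lambda$. Let $\mathcal F_n$ be generated by $X_0,\dots,X_n$ and the following data:

- for (PC), the trajectories up to time $n$ of the particles seen before $n$;
- for (EX), the stirring up to time $n$ and the colours of the labels seen before $n$.

Suppose that $n$ is a record and $C_t(n)$ holds. Let a trajectory $Y$ lie in $X_k+\Lambda$ at time $k<n$ and in $X_{n+s}+\Lambda$ at time $n+s$, where $m\le s\le t$. With $j=n+s-k$,
$$|Y_{k+j}-Y_k|\ge w(n-k)+ws/2-b-2R\ge wj/4. \tag{5}$$

*Old particles are rarely seen again.* Let $B_{k,j}$ be the event that some particle first seen at time $k$ has $|Y_{k+j}-Y_k|\ge wj/4$. Then $B_{k,j}\in\mathcal F_{k+j}$, and $P(B_{k,j}\mid\mathcal F_k)\le Ce^{-cj}$ by (1). For (PC) we use here that, given $\mathcal F_k$, the trajectories not yet seen form a Poisson process whose intensity is a restriction of the equilibrium intensity.

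Call $n$ *spoiled* if $B_{k,j}$ occurs for some $k<n$ and $j\ge\max(m,n-k)$. The number of spoiled $n\le N$ is at most $\sum_{j\ge m}j\sum_{k<N}1_{B_{k,j}}$.

For fixed $j$, the variables $1_{B_{k,j}}-P(B_{k,j}\mid\mathcal F_k)$ are orthogonal when their indices differ by at least $j$. So their sum over $k<N$ has $L^2$ norm at most $C(jNe^{-cj})^{1/2}$. Multiply by $j$, sum over $j$, and apply Borel–Cantelli along powers of two. This shows that spoiled times have upper density at most $Ce^{-cm}$.

*Otherwise the walk sees equilibrium.* Let $C_t'(n)\in\mathcal F_{n+t}$ be the event that $n$ is a record, $C_t(n)$ holds, and no particle seen before $n$ is seen during $[n+m,n+t)$. Modify the environment as follows.

- For (EX), resample the colours of the labels seen before $n$.
- For (PC), replace the trajectories meeting $\{(x,k):k<n,\ x\in X_k+\Lambda\}$ by the trajectories of an independent cloud that meet this set.

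Given $\mathcal F_n$, the modified environment is in equilibrium from time $n$ on. The conditional probability that an added trajectory lies in $X_k+\Lambda$ at some time $k<n$, and moves $wj/4$ in the next $j$ steps for some $j\ge m+n-k$, is at most $Ce^{-cm}$.

Outside that event, on $C'_t(n)$, (5) shows that the walk sees the same values in both environments during $[n+m,n+t)$. It therefore coincides with the walk in the modified environment started from $(X_{n+m},n+m)$ and driven by the same random numbers. Summing over $X_{n+m}-X_n$ gives
$$P(C'_t(n)\mid\mathcal F_n)\le Ce^{-cm}+\Psi_\rho(m,t).$$
By (5), an unspoiled record satisfying $C_t(n)$ also satisfies $C'_t(n)$. The martingale law of large numbers, applied in each residue class modulo $t$, now proves (4).

*Conclusion.* Suppose the proposition fails. By compactness, $\mathcal U$ is covered by finitely many open balls $B(u,\varepsilon)$, with $u\in\mathcal U$ and $\varepsilon\le w/2$, for which the probability in (3) vanishes. For these pairs, $\Psi_\rho(m,t)\to0$ as $t\to\infty$, for all $m$ and $b$.

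At each $\rho_i$, choose a path with $\limsup X_n\cdot e/n\ge2w$ that satisfies (4) for these pairs and all admissible $b,m,t$. The running maximum of $X_n\cdot e-wn$ increases only at records, and by at most $R$ each time. So records have upper density at least $w/R$.

Consider the empirical measures of the shifts of the sequence $(X_{n+1}-X_n,\,1\{n\text{ is a record}\})$. Take a limit along a subsequence realizing that upper density, and then a subsequential limit as $i\to\infty$. This gives a shift-invariant law $\nu$ on $(\mathcal J\times\{0,1\})^{\mathbb Z}$. Let $(x_s)_{s\in\mathbb Z}$ be the associated path, with $x_0=0$, and let $A$ be the event that time $0$ is marked. Then:

- $\nu(A)\ge w/R$;
- almost surely on $A$, we have $-x_{-s}\cdot e\ge ws$ for all $s\ge0$;
- $\nu(A\cap C_t(0))\le Ce^{-cm}+\Psi_\rho(m,t)$.

Letting $t\to\infty$ and then $m\to\infty$ gives $\nu(A\cap C_\infty(0))=0$ for each of our pairs and every $b$.

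By the ergodic theorem, $x_s/s$ converges $\nu$-almost surely to the same limit as $s\to+\infty$ and as $s\to-\infty$. On $A$ this limit lies in $\mathcal U$, hence in one of the balls. So $C_\infty(0)$ holds for one of the pairs and some $b$. This contradicts $\nu(A)>0$. ∎

Taking $\rho_i=\rho$, we obtain the following dichotomy: **either $X_n/n\to0$ almost surely, or (3) holds for some $u\ne0$.**

## 3. Proof of Theorem 1 for $d=1$

By the dichotomy, it suffices to show that $\limsup X_n/n$ and $\liminf X_n/n$ are almost surely constant. By reflection we need only treat the first. We use the martingale argument of Zerner and Merkl [17].

Suppose $A=\{\limsup X_n/n>r\}$ has probability strictly between $0$ and $1$. Let $h(x,n)$ be the probability of $A$, given the whole environment, for the walk started from $x$ at time $n$. Let $\Gamma\ne\{0\}$ be the group generated by $\mathcal J-\mathcal J$.

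If $x-x'\in\Gamma$ and $|x-x'|\le2R$, then walks from $x$ and $x'$ can reach a common point in the same bounded number of steps. By ellipticity there is therefore $c_0>0$ such that, for all such pairs,
$$|h(x,n)-h(x',n)|\le1-3c_0. \tag{6}$$

Since $h(X_n,n)\to1_A$, for some $n_0$ both of the events
$$A\cap\{h(X_n,n)>1-c_0\ \ \forall n\ge n_0\},\qquad A^c\cap\{h(X_n,n)<c_0\ \ \forall n\ge n_0\}$$
have positive probability.

The space-time environment is a factor of an i.i.d. field indexed by $\mathbb Z$, so it is mixing under spatial shifts. Take a large $y\in\Gamma$ with $y>2Rn_0$, and run conditionally independent walks from $0$ and from $y$. With positive probability they realize the first and the second event respectively.

The first walk then catches up with the second. This first happens after time $n_0$, and at that time their difference lies in $\Gamma\cap[0,2R]$. This contradicts (6). ∎

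## 4. What the walk sees after a blind run

Sections 4–6 concern (PC) with $d\ge2$. Fix $0<\gamma\le1/100$ with $\gamma(1+2\log(1/\kappa))\le1/5$. For a large parameter $n$, put $\ell=\lceil\gamma\log n\rceil$, so that
$$\kappa^{2\ell}n^{-\gamma}\ge\kappa^2n^{-1/5}. \tag{7}$$

We use Wu's concentration inequality [15]. Let $F$ be a bounded function of a Poisson process $\xi$ with intensity $\nu$, and let $D_xF=F(\xi+1_x)-F(\xi)$. If $|D_xF|\le B$ and $\int(D_xF)^2\,d\nu\le A$, then
$$P(|F-EF|>y)\le2\exp\Big\{-\frac y{2B}\log\Big(1+\frac{By}A\Big)\Big\}. \tag{8}$$

The $\delta$-*thinning* of a configuration keeps each particle independently with probability $\delta$. The next lemma is a form of reverse hypercontractivity; compare [12].

**Lemma 5.** For every $K\ge1$ there is $\delta\in(0,1/2]$ with the following property for all large $n$. Let $Q\le n^K\pi$, and let $\xi$ be the $\delta$-thinning of $\eta_\ell$. Then every measurable $g$ with values in $[0,1]$ satisfies
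$$E_Q\,g(\xi)\ge n^{-\gamma}\big(E\,g(\xi)-n^{-2}\big).$$

*Proof.* Constants in this proof may depend on $K$, but not on $\delta\le1/2$. Put $f=dQ/d\pi\le n^K$ and $\rho'=(1-\delta)\rho$.

Under $P$, given $\xi$, we have $\eta_0=\zeta+\omega$. Here $\zeta$ is obtained by moving each particle of $\xi$ from $x$ to $y$ with probability $p_\ell(y,x)$, and $\omega$ is an independent Poisson($\rho'$) field. The density of the law of $\xi$ under $P_Q$, relative to its law under $P$, is
$$Z(\xi)=E[f(\zeta+\omega)\mid\xi].$$
It suffices to show that $P(Z<n^{-\gamma})\le n^{-2}$.

*The effect of one extra particle.* Fix $\xi$ with $Z(\xi)>0$, and put $I=\log(n^K/Z(\xi))$. Let $\mu$ be the law of $\omega$ after weighting by $f(\zeta+\omega)/Z(\xi)$. Its density is at most $e^I$. Put $m(y)=E_\mu\omega(y)/\rho'$. The Mecke formula gives
$$r(x):=\frac{Z(\xi+1_x)}{Z(\xi)}=\sum_yp_\ell(y,x)\,m(y).$$

Let $\varphi(s)=s\log s-s+1$. The entropy inequality, applied to linear functions of $\omega$, gives $\rho'\sum_y\varphi(m(y))\le I$. Since $p_\ell$ is doubly stochastic and at most $C/\ell$, Jensen's inequality yields
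$$\sum_x\varphi(r(x))\le CI,\qquad \sup_x\varphi(r(x))\le CI/\ell. \tag{9}$$

We also claim that
$$Z(\xi)\ge1/n\quad\Longrightarrow\quad\inf_xr(x)\ge c. \tag{10}$$
Indeed, in this case $I\le(K+1)\ell/\gamma$. By the local central limit theorem, for any fixed $A$ and large $\ell$, there is a set $D$ of at least $A\ell^{d/2}$ sites on which $p_\ell(\cdot,x)\ge c_A\ell^{-d/2}$. Choose $A$ so large that
$$P\big(\omega(D)<\rho'|D|/2\big)\le e^{-\rho'|D|/8}\le e^{-I}/2 .$$
Then $E_\mu\omega(D)\ge\rho'|D|/4$, so $r(x)\ge Ac_A/4$. This proves (10).

*Concentration.* Put $F=\log(Z+1/n)$ and $\lambda=Z/(Z+1/n)$. Then
$$e^{D_xF}=1-\lambda+\lambda r(x),\qquad\text{so}\qquad\varphi(e^{D_xF})\le\lambda\varphi(r(x)).$$
Since $\lambda\le\min(1,nZ)$, we have $\lambda I\le(K+1)\log n+1$. Hence (9) bounds $e^{D_xF}$ above by a constant. It is also bounded below by a positive constant: this is clear if $\lambda\le1/2$, and follows from (10) otherwise.

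On compact subsets of $(0,\infty)$ we have $(\log s)^2\le C\varphi(s)$. So there is $B$, independent of $\delta$, with
$$|D_xF|\le B,\qquad\sum_x(D_xF)^2\le B\log n.$$
These bounds also hold if $Z(\xi)=0$, because the Mecke formula then gives $Z(\xi+1_x)=0$.

Under $P$, the field $\xi$ is Poisson with intensity $\delta\rho$. For $\delta$ small enough, (8) gives
$$P\big(|F-EF|>\tfrac\gamma4\log n\big)\le n^{-K-2}.$$
Consequently $1\le Ee^F\le n^{\gamma/4}e^{EF}+2n^{-2}$. Outside an event of probability $n^{-2}$, we therefore have $Z\ge\frac12n^{-\gamma/2}-n^{-1}\ge n^{-\gamma}$. ∎

Now consider the *delayed walk*, started at the origin at time $2\ell$. Write $X_s$ for its position after $s$ steps. Under $P$ it has the law of the original walk.

Let $\sigma\le\infty$ be a stopping time of its path. The *transcript* $\mathcal T_t$ consists of $X_0,\dots,X_{t\wedge\sigma}$, together with the trajectories during $[\ell,\,2\ell+(t\wedge\sigma)]$ of the particles seen at steps $s<t\wedge\sigma$. Define
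$$G_t(x)=\sum_{t\le s<\sigma}p_{\ell+s}(x,X_s+\Lambda).$$

**Lemma 6.** Let $K,\delta,n,Q$ be as in Lemma 5. Suppose $G_0(x)\le\delta$ for all paths and all $x$.

(a) Every event $A$ determined by $\mathcal T_\infty$ satisfies $P_Q(A)\ge n^{-\gamma}(P(A)-n^{-2})$.

(b) If also $G_t(x)\le1/(2m)$ for all paths and all $x$, where $m\in\mathbb N$, then
$$E_Q\big\|P_Q(\mathcal T_\infty\in\cdot\mid\mathcal T_t)-P(\mathcal T_\infty\in\cdot\mid\mathcal T_t)\big\|\le\Big(\frac{K\log n}m\Big)^{1/2}.$$

*Proof.* We generate the transcript by a variant of soft local times [14]. Give each particle of $\eta_\ell$ an independent uniform mark $U\in[0,1]$. For a fixed path of the walk, let $H_s(x)$ be the probability that a particle at $x$ at time $\ell$ is seen at some step before $s\wedge\sigma$. This depends only on $X_0,\dots,X_{s-1}$. Moreover $H_\infty\le G_0$ and $H_\infty-H_t\le G_t$.

At step $s<\sigma$, declare a particle from $x$ to be first seen if $H_s(x)<U\le H_{s+1}(x)$. Sample its trajectory conditionally on its being first seen at that step, and let it move freely afterwards. The particles seen so far determine the jump law of the walk.

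In both this construction and the original process, given the past, each unseen particle is independently seen at step $s$ with probability $(H_{s+1}-H_s)/(1-H_s)$. Its conditional trajectory law is also the same. So the two transcripts have the same law.

Only particles with $U\le\delta$ are ever used. Thus $\mathcal T_\infty$ is generated from the $\delta$-thinning of $\eta_\ell$ by a kernel that does not depend on the initial law. Lemma 5 gives (a).

For (b), condition on $\mathcal T_t$. Let $\zeta$ be the configuration at time $\ell$ of the particles not yet seen. Under $P$ it is Poisson with intensity $\rho(1-H_t)$. Under either law, given $\zeta$, the rescaled marks $(U-H_t)/(1-H_t)$ of these particles are independent and uniform. Only rescaled marks at most $1/m$ can be used later. So the rest of the transcript is generated from the $1/m$-thinning of $\zeta$.

This thinning divides relative entropy with respect to a Poisson law by at least $m$. To see this, assign each particle uniformly to one of $m$ classes, which leaves the relative entropy unchanged. Under the Poisson law the classes are independent, so their $m$ equal relative entropies sum to at most the total.

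By the chain rule, the expected conditional relative entropy of $\zeta$ is at most $K\log n$. Data processing, Pinsker's inequality and Jensen's inequality give (b). ∎

We need two bounds on $G$. If $d\ge3$, then (1) gives, for every path,
$$G_t(x)\le C(\ell+t)^{-1/2}. \tag{11}$$

Next let $d\ge2$, $u\ne0$ and $0<\varepsilon\le|u|/12$. If $|X_s-su|\le\varepsilon(s+\ell)$ for all $s<\sigma$, then, uniformly in $x$ and the path,
$$G_0(x)\le C\varepsilon/|u|+o(1)\quad\text{as }\ell\to\infty. \tag{12}$$
Indeed, steps with $|x-su|>3\varepsilon(s+\ell)$ contribute $o(1)$ in total, by (1). Any two remaining steps $s<s'$ satisfy $(s'-s)|u|\le6\varepsilon(s'+\ell)$, so $s'+\ell\le(1+12\varepsilon/|u|)(s+\ell)$. Each such step $s$ contributes at most $C/(s+\ell)$, and (12) follows.

## 5. Proof of Theorem 1 for $d\ge2$

By the dichotomy of Section 2 and Borel–Cantelli, it suffices to prove the following.

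**Proposition 7.** If (3) holds for some $u\ne0$, then for every $\varepsilon>0$ we have $|X_n-nu|\le\varepsilon n$ w.o.p.

*Proof.* Fix $K$ and take $\delta$ from Lemma 5. Let $\varepsilon$ be small enough that (12) gives $G_0\le\delta$ for large $n$. Let $\sigma$ be the first $s$ with $|X_s-su|>\varepsilon(s+\ell)$. By (3), applied with $\varepsilon/2$, we have $P(\sigma=\infty)\ge c>0$ for large $n$.

For the original walk, define
$$A=\{|X_s-su|\le\varepsilon s+5R\ell\ \text{ for all }s\ge0\}.$$
This event occurs if the first $2\ell$ steps are blind and the subsequent delayed walk has $\sigma=\infty$. The blind steps are independent of the environment, and the condition $Q\le n^K\pi$ is invariant under translations. So Lemma 6(a) and (7) give $P_Q(A)\ge n^{-1/4}$ for all $Q\le n^K\pi$.

Call $\eta$ *bad* if $P_\eta(A)<n^{-1/4}$. Bad configurations have $\pi$-measure less than $n^{-K}$, since otherwise we could take $Q=\pi(\cdot\mid\text{bad})$. By (2), none of $\hat\eta_0,\dots,\hat\eta_n$ is bad, except with probability $O(n^{d+1-K})$.

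Divide the path into attempts. An attempt ends when the increments since its start first violate the inequality defining $A$, and the next attempt then begins. An attempt started from a configuration that is not bad lasts forever with probability at least $n^{-1/4}$.

By the strong Markov property, at most $2\sqrt n$ attempts begin by time $n$, except with probability $e^{-n^{1/4}}+O(n^{d+1-K})$. When this holds,
$$|X_n-nu|\le\varepsilon n+2\sqrt n\,(5R\ell+2R)\le2\varepsilon n.$$
Here $K$ is arbitrary, and for each $K$ we may take $\varepsilon$ arbitrarily small. ∎

## 6. Proof of Theorem 2

Assume that $d\ge3$, or that $d=2$ and $v\ne0$.

### Approximate regeneration

**Proposition 8.** Fix $K$, and put $t=\lfloor\sqrt n\rfloor$. For large $n$ there is an event $D$, determined by $X_0,\dots,X_t$ and with $P(D)\ge1/2$, such that the following holds.

Let $\Pi$ be the law of a path that takes $2\ell$ independent steps of law $a$ and then continues independently with law $P(\cdot\mid D)$. For every $Q\le n^K\pi$, an extension of $P_Q$ carries a random time $\tau\le n$, whose law does not depend on $Q$, such that
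$$\big\|\mathrm{Law}\big(\tau,X_\tau,(X_{\tau+s}-X_\tau)_{s\ge0}\big)-\mathrm{Law}(\tau,X_\tau)\otimes\Pi\big\|\le Cn^{-1/20}.$$

*Proof.* Put $K'=K+d+2$, and take $\delta$ from Lemma 5 for $K'$.

*Choice of $\sigma$.* If $d\ge3$, take $\sigma=\infty$. If $d=2$, choose $\varepsilon$ so that (12), with $u=v$, gives $G_0\le\delta$. Let $\sigma$ be the first $s$ at which either

- $|X_s-sv|>\varepsilon(s+\ell)$, or
- $s\ge t$ and $|X_s-X_r|<|v|(s-r)/2$ for some $r\le s-s^{3/4}$.

Put $D=\{\sigma>t\}$. In both cases,
$$P(D)\to1,\qquad P(t<\sigma<\infty)=O(1/n),\qquad G_0\le\delta,\qquad G_t\le Cn^{-1/8}. \tag{13}$$

For $d\ge3$ this follows from (11). For $d=2$, the probability estimates follow from Proposition 7 and (2). To bound $G_t(x)$, consider steps $s<\sigma$ in $[T,2T)$, where $T\ge t$. Those with $|X_s-x|\le T^{2/3}$ lie within $(2T)^{3/4}$ of one another, so they contribute at most $CT^{-1/4}$. The others contribute at most $CTe^{-cT^{1/3}}$. Summing over $T=2^jt$ proves (13).

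*Splitting.* Let $Q\le n^{K'}\pi$, and consider the delayed walk. Let $Z_t$ be the density of the law of $\mathcal T_t$ under $P_Q$ relative to its law under $P$. Lemma 6(a), applied to $\{Z_t<n^{-\gamma}/2\}$, shows that this event has $P$-probability at most $2n^{-2}$. Put
$$D'=D\cap\{Z_t\ge n^{-\gamma}/2\},\qquad q_0=\frac{n^{-\gamma}}4,\qquad\psi=\frac{q_0\,1_{D'}}{Z_t\,P(D')}.$$
Then $0\le\psi\le1$ and $E_Q\psi=q_0$.

Under the law $q_0^{-1}\psi P_Q$, the transcript $\mathcal T_t$ has law $P(\cdot\mid D')$, and its continuation has law $P_Q(\cdot\mid\mathcal T_t)$. By Lemma 6(b), the distance between the law of $\mathcal T_\infty$ and its law under $P(\cdot\mid D)$ is at most
$$Cq_0^{-1}(n^{-1/8}\log n)^{1/2}+O(n^{-2})=O(n^{-1/20}).$$
Since $P(\sigma<\infty\mid D)=O(1/n)$, the same estimate holds for the whole unstopped path.

An *attempt* lasts $T=2\ell+t$ steps. It *succeeds* if its first $2\ell$ steps are blind and an independent uniform variable is less than $\psi$. Here $\psi$ is computed for $Q$ translated by the endpoint of the blind run. Success does not depend on anything after time $T$, and its probability is exactly $q=\kappa^{2\ell}q_0\ge n^{-1/4}$. Given success, the law of the path is within $O(n^{-1/20})$ of $\Pi$.

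*Iteration.* Now let $Q\le n^K\pi$, and start attempts at the times $jT\le n$. Let $A_{j,x}$ be the event that the first $j$ attempts fail and $X_{jT}=x$.

If $P_Q(A_{j,x})\ge n^{-d-2}$, then by (2) the conditional law of $\hat\eta_{jT}$ is at most $n^{K'}\pi$. We use the attempt designed for that law. Otherwise we declare success independently with probability $q$. The events $A_{j,x}$ of this second kind have total probability $O(1/n)$.

Let $\tau$ be the starting time of the first successful attempt, or $n$ if there is none. Its law depends only on $q,T,n$. The probability of no success is at most $(1-q)^{n/T}=O(1/n)$. Apply the Markov property and the estimate for one attempt on each $A_{j,x}$ of the first kind. This proves the proposition. ∎

Since $\tau\le n$ and its law does not depend on $Q$, we obtain, for all $Q\le n^K\pi$,
$$\big\|P_Q\big((X_{n+s}-X_n)_{s\ge0}\in\cdot\big)-P\big((X_{n+s}-X_n)_{s\ge0}\in\cdot\big)\big\|\le C_Kn^{-1/20}. \tag{14}$$

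### The fluctuation exponent

Fix a unit vector $e$. Put $S_n=e\cdot(X_n-nv)$, $V(n)=\operatorname{Var}S_n$, and
$$\chi=\inf\Big\{b>0:\ \max_{s\le n}|S_s|\le n^b\ \text{ w.o.p.}\Big\}\le1.$$
By (2), bounds that hold w.o.p. also hold for the increments after all times up to any fixed power of $n$. Since $|S_n|\le2Rn$, they imply the corresponding moment bounds.

**Step 1: $\chi>0$.** Apply Proposition 8 with $K=d+1$. Put $y=n^{-1/50}e$ and
$$\Phi(m)=\sup_{m'\ge m}\big|E[\exp(iy\cdot X_{m'})\mid D]\big|.$$
Given $D$ and $X_t=x$, the law of $\hat\eta_t$ is at most $n^{d+1}\pi$, except for values of $x$ of total probability $O(1/n)$. We may therefore regenerate after time $t$.

The characteristic function of one blind step has modulus at most $1-cn^{-1/25}$ at $y$. Since $t+\tau+2\ell\le3n$, the form of $\Pi$ gives
$$\Phi(m+3n)\le(1-cn^{-1/25})\,\Phi(m)+Cn^{-1/20}.$$
Iterating $n$ times gives $\Phi(3n^2)=O(n^{-1/100})$. If $\chi$ were zero, then $n^{-1/50}S_{3n^2}\to0$ in probability. As $P(D)\ge1/2$, this would force $\Phi(3n^2)\to1$. Hence $\chi>0$.

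**Step 2: approximate additivity.** Choose $\beta>0$ with $3\beta<\min(\chi/2,1/40)$. If $\chi>1/2$, also require $2\chi-2\beta>1$. Fix $0<\varepsilon<\beta\chi/4$, and put $g=\lfloor\sqrt n\rfloor$.

Let $n\le n'\le2n$. Condition on $X_n$, discard its values of probability less than $n^{-d-1}$, and apply (2) and (14) at scale $g$. The pair $(S_n,\,S_{n+n'}-S_{n+g})$ is then within $O(n^{-1/40})$ in total variation of an independent pair distributed as $S_n$ and $S_{n'}-S_g$.

These variables are $O(n^{\chi+\varepsilon})$ w.o.p. The omitted increments, of length $g$, are $O(n^{\chi/2+\varepsilon})$ w.o.p. Therefore
$$ES_{n+n'}=ES_n+ES_{n'}+O(n^{\chi-2\beta}),$$
$$V(n+n')=V(n)+V(n')+O(n^{2\chi-2\beta}).$$

Suppose a function $h$ satisfies $h(n+n')=h(n)+h(n')+O(n^b)$ for $n\le n'\le2n$. If $b>1$, repeated halving gives $h(n)=O(n^b)$. If $0<b<1$, the limit of $2^{-k}h(2^kn)$ exists and differs from $h(n)$ by $O(n^b)$. This limit is exactly additive for $n\le n'\le2n$, hence linear in $n$.

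Theorem 1 gives $ES_n=o(n)$, so $ES_n=O(n^{\chi-2\beta})$. Also $V(n)=o(n)$ if $\chi<1/2$. Hence one of the following holds:

- (i) $V(n)=O(n^{2\chi-2\beta})$;
- (ii) $\chi=1/2$ and $V(n)/n$ has a positive limit.

**Step 3: martingale approximation.** Let $k=\lceil n^\beta\rceil$. For $0\le i\le k$, let $W_i=S_{(i+1)n}-S_{in+g}$, replaced by zero if its modulus exceeds $n^{\chi+\varepsilon}$. Let $\mathcal G_i$ be the history of the walk and the environment up to time $in$.

For $j=1,2$, consider the two sets of configurations
$$\{\eta:\ \pm(E_\eta W_0^j-EW_0^j)>n^{j\chi-2\beta}\}.$$
For every $K$, each has $\pi$-measure less than $n^{-K}$ when $n$ is large. Otherwise, condition $\pi$ on it. Then (14) at scale $g$ bounds the difference of means by $Cn^{j(\chi+\varepsilon)-1/40}=o(n^{j\chi-2\beta})$, a contradiction.

By (2) and the Markov property, w.o.p. for all $i\le k$,
$$E[W_i\mid\mathcal G_i]=O(n^{\chi-2\beta}),\qquad\operatorname{Var}(W_i\mid\mathcal G_i)=V(n)+O(n^{2\chi-2\beta}). \tag{15}$$
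The martingale $M_j=\sum_{i<j}(W_i-E[W_i\mid\mathcal G_i])$ has increments bounded by $2n^{\chi+\varepsilon}$. Each omitted gap and each conditional mean is $O(n^{\chi-2\beta})$ w.o.p. So, w.o.p.,
$$\max_{s\le kn}|S_s-M_{\lfloor s/n\rfloor}|\le2n^{\chi+\varepsilon}. \tag{16}$$

**Step 4: case (i) is impossible.** In that case (15) gives $\langle M\rangle_k\le n^{2\chi}$ w.o.p. For increments bounded by $B$, Freedman's inequality [8] states that
$$P\Big(\max_{j\le k}|M_j|\ge y,\ \langle M\rangle_k\le A\Big)\le2\exp\Big(-\frac{y^2}{2(A+By)}\Big).$$
Together with (16), it gives $\max_{s\le n^{1+\beta}}|S_s|\le2n^{\chi+2\varepsilon}$ w.o.p. Hence $\chi\le(\chi+2\varepsilon)/(1+\beta)<\chi$, a contradiction.

**Step 5: conclusion.** Case (ii) holds for every $e$, so $\operatorname{Cov}(X_n)/n$ converges to a positive definite matrix $\Sigma$. Form the vector martingale of Step 3 coordinatewise. The proof of (15), applied also to products of two coordinates, shows that the conditional covariances of its increments are $n\Sigma+o(n)$, uniformly in $i$, w.o.p.

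Given $N$, take $n=\lceil N^{1/(1+\beta)}\rceil$. The martingale increments and the error (16) are $O(n^{1/2+\varepsilon})=o(\sqrt N)$. The predictable covariation of $N^{-1/2}M_{\lfloor Nr/n\rfloor}$ converges in probability to $r\Sigma$ for $0\le r\le1$. The martingale functional central limit theorem [7, Theorem 7.1.4] completes the proof. ∎

## 7. Proof of Theorem 3

Consider the nearest-neighbour model on (EX). Until the final subsection we do not use the order of $p_\circ$ and $p_\bullet$. We omit integer parts.

Attach an independent uniform variable to each point $(x,n)$. Together with $\eta_n(x)$, it determines an arrow to the left or right. A *path* follows the arrows. Paths with the same parity of $x+n$ cannot cross. Define:

- $L(w,T)$, the probability that some path goes from $w$ to $0$ within the time interval $[0,T]$;
- $N(w,T)$, the probability that some path stays in $[0,2w]$ throughout $[0,T]$;
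- $J(w,T)=L(w,3T)+N(w,T)$.

By starting a crossing at its last visit to $w$, we may assume that it stays in $[0,w]$.

Call the cell $(i,j)$ *bad* if $[iw,(i+1)w]$ is crossed leftwards during $[jT,(j+3)T]$, or if some path stays in $[iw,(i+2)w]$ throughout $[jT,(j+1)T]$. This has probability at most $J(w,T)$.

A leftward crossing of $[iw,(i+1)w]$ either covers a whole time slot $[jT,(j+1)T]$ or is contained in three consecutive slots. So a crossing completed by time $T'$ makes some cell $(i,j)$ with $j\le T'/T$ bad. In particular,
$$L(w,T')\le(T'/T+1)\,J(w,T). \tag{17}$$

### Two decoupling estimates

**Lateral decoupling** (as in [1, 10]). Let $I_1,\dots,I_k$ be intervals at mutual distance at least $r$. Assume $k,|I_j|\le r^3$ and $T\le r^{1.995}$. If $A_j$ depends only on the arrows in $I_j\times[0,T]$, then
$$P\Big(\bigcap_jA_j\Big)=\prod_jP(A_j)+O(r^{-10}). \tag{18}$$
To see this, restrict the stirring to the $r/3$-neighbourhood of each $I_j$. The resulting events are independent. They agree with the original ones unless some label, traced backwards from $I_j\times[0,T]$, travels distance $r/4$. That has probability at most $C\exp(-cr^{0.005})$.

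**Temporal decoupling.** Let $I$ be an interval with $|I|\le5w$. Let $A$ depend only on $\eta_0|_I$, the stirring and the uniform variables. Write $A^g$ for its shift in time by $g\ge w^{2.05}$. For large $w$, locally uniformly in $\rho$,
$$\pi\big\{\eta:\ P_\eta(A^g)>w^{0.01}P(A)^{1/2}\big\}\le w^{-20}. \tag{19}$$

To prove this, let $f\le w^{20}$ be a probability density with respect to $\pi$. Let $\hat f(S)$ be its coefficients in the orthonormal product basis of $L^2(\pi)$. Let $\mathcal S$ be the set of initial positions of the labels that occupy $I$ at time $g$. This set is independent of the colours. Liggett's comparison with independent walks [11, Proposition VIII.1.7] gives
$$P(S\subset\mathcal S)\le\prod_{y\in S}p_g(y,I)\le(Cw^{-0.025})^{|S|}.$$
Condition on the stirring up to time $g$, replace $f$ by its conditional expectation given $\eta_0|_{\mathcal S}$, and apply Cauchy–Schwarz. This gives
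$$P_{f\pi}(A^g)^2\le P(A)\sum_S(Cw^{-0.025})^{|S|}\hat f(S)^2.$$

Hypercontractivity for biased bits [13, Chapter 10] states that for each $q>1$ there is $\delta>0$, locally uniform in $\rho$, with $\sum_S\delta^{|S|}\hat f(S)^2\le\|f\|_q^2$. Choose $q$ with $20(1-1/q)=0.01$, so that $\|f\|_q\le w^{0.01}$. Then $P_{f\pi}(A^g)\le w^{0.01}P(A)^{1/2}$ for large $w$. If (19) failed, conditioning $\pi$ on the set in (19) would contradict this bound.

### A finite-size criterion

**Lemma 9.** There is $w_0$, locally uniform in $\rho$, with the following property. If $J(w,w^{1.9})\le w^{-0.8}$ for some $w\ge w_0$, then $v(\rho)\ge0$.

*Proof.* Put $T=w^{1.9}$, $W=w^{1.1}$ and $T'=W^{1.9}=w^{2.09}$. We show that the hypothesis passes from $w$ to $W$.

By (17), $L(w,3T')\le1/2$. A crossing of $[0,W]$ crosses each of $w^{0.05}/3$ intervals of length $w$ at mutual distance $w^{1.05}$. So (18) gives $L(W,3T')=O(w^{-10})$.

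To bound $N(W,T')$, put $k=\lceil2W/w\rceil+1$. A *trial* consists of the cells $(i,j)$ with $-1\le i\le k$ and $0\le j\le k$, or a time shift of this family. It has $O(w^{0.2})$ cells and lasts a time $O(w^2)$.

Suppose none of these cells is bad, and consider a path starting at a nonnegative site. If it has reached $[iw,\infty)$ by time $iT$, where $0\le i<k$, then from that moment it stays above $(i-1)w$ until time $kT$. It cannot remain in $[(i-1)w,(i+1)w]$ throughout $[iT,(i+1)T]$. So it passes $(i+1)w$ by time $(i+1)T$. By induction, it leaves $[0,2W]$ during the trial.

Place $w^{0.04}/3$ trials in $[0,T']$, each preceded by a wait of length $w^{2.05}$. Outside a stirring event of probability $O(w^{-10})$, the badness of a cell is determined by later randomness and by the configuration at its starting time in an interval of length $5w$. So (19) applies to each cell.

Condition on the history at the start of a wait. Unless the configuration at that time lies in a set of $\pi$-measure $O(w^{-19})$, the next trial contains a bad cell with probability at most
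$$Cw^{0.2}\,w^{0.01}\,w^{-0.4}\le1/2.$$
By the Markov property and stationarity, $N(W,T')\le2^{-w^{0.04}/3}+O(w^{-18})$.

Thus $J(W,W^{1.9})\le W^{-0.8}$. By iteration, $L(w,3w^{1.9})\to0$ along a sequence $w\to\infty$. This is impossible if $X_n/n\to v<0$. ∎

**Lemma 10.** If $v=v(\rho)>0$, then there is $C$ such that $J(w,w^{1.9})\le Cw^{-0.9}$ for arbitrarily large $w$.

*Proof.* *Confinement.* For large $w$ and $w\le T\le w^{1.99}$, we claim that
$$N(w,T)\le Cw/T. \tag{20}$$
We may assume that $T/w$ is large. With probability at least $3/4$, the paths from $(-1,0)$ and $(-2,0)$ are both beyond $vT/2$ at time $T$. By non-crossing, no path then stays in $[0,vT/2]$ throughout $[0,T]$. This interval contains $k\ge vT/(12w)$ translates of $[0,2w]$ at mutual distance at least $w$. So (18) gives $(1-N(w,T))^k\ge1/2$, which proves (20).

*Fast crossings.* For fixed $A$, we claim that $L(w,3Aw)\to0$ as $w\to\infty$. At each multiple of $w/4$ up to time $3Aw$, start paths from two adjacent sites near $w/2$. There are $O(A)$ of them. Since $\inf_nX_n>-\infty$ almost surely, with probability tending to one none of them ever hits $0$. A path at site $w$ lies to the right of the most recently started path of its parity, so it cannot reach $0$ either.

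*Slower crossings.* Call $(w,A)$ *good* if $L(w,3Aw)\le1/A$. Let $A_0$ be a large constant. Suppose $(w,A)$ is good, with $w$ large and $A_0\le A\le w^{0.93}$. Put
$$A'=\min(A^{3/2},w^{0.93}),\qquad k=\lceil3\log A\rceil,\qquad w'=2kw,\qquad T'=3A'w'.$$
Then $T'\le w^{1.99}$. By (20), $J(w,Aw)\le C/A$. So (17) gives
$$L(w,T')\le CkA^{-1/2}\le1/2.$$
The interval $[0,w']$ contains $k$ intervals of length $w$ at mutual distance at least $w$. By (18),
$$L(w',T')\le2^{-k}+O(w^{-10})\le1/A'.$$
Hence $(w',A')$ is good.

By the bound on fast crossings, $(w,A_0)$ is good for all large $w$. Start from such a pair and iterate. As long as $A'=A^{3/2}$, the quantity $\log A$ grows exponentially in the number of steps, whereas $\log w$ grows quadratically. So at some step $A'=w^{0.93}$.

At that step $w'\le Cw\log w$, so $A'\ge(w')^{0.9}$. Therefore $L(w',3(w')^{1.9})\le(w')^{-0.9}$. Together with (20), this proves the lemma. ∎

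### Conclusion

By Theorem 1, the speed $v(\rho_c)$ exists. Suppose it is positive. Lemma 10 gives arbitrarily large $w$ with $J(w,w^{1.9})<w^{-0.8}$ at $\rho_c$. Fix such a $w$, larger than the threshold $w_0$ for a neighbourhood of $\rho_c$. By continuity, the inequality also holds at some $\rho<\rho_c$ in that neighbourhood. Lemma 9 then gives $v(\rho)\ge0$, contradicting the result of [5, 10] that $v<0$ on $(0,\rho_c)$.

The reflected argument excludes $v(\rho_c)<0$. Hence $v(\rho_c)=0$.

Finally, suppose $\rho_i\to\rho_c$ and $|v(\rho_i)|$ stays bounded away from zero. Pass to a subsequence of constant sign. Proposition 4 gives $u\ne0$ satisfying (3) at $\rho_c$, which contradicts $X_n/n\to0$. So $v$ is continuous at $\rho_c$. ∎
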